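\documentclass{amsart}
\usepackage{amssymb}
\allowdisplaybreaks[4]

\newcommand{\R}{\mathbb{R}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\vn}[1]{\lVert #1\rVert}
\newcommand{\inner}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[The Willmore flow below $8\pi$]{The Willmore flow of closed surfaces
below $8\pi$: area bounds and blowup at infinite time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Willmore flow of closed surfaces in $\R^3$ of arbitrary genus and
energy at most $8\pi$. We prove, with no symmetry assumption, that the area stays
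between two positive constants and that the surfaces have a unique limit. A
solution that exists for all time either converges smoothly or loses its handles
and tends to a round sphere. We show that the second alternative occurs in every
positive genus. Global existence therefore does not imply smooth convergence, even
for tori with energy arbitrarily close to $2\pi^2$.
\end{abstract}

\maketitle

\section{Introduction}

Let $S_0$ be a smooth closed connected surface immersed in $\R^3$. Its
\emph{Willmore flow} is the maximal smooth family $f:S_0\times[0,T)\to\R^3$ that
starts at $S_0$ and satisfies
\begin{equation}\label{WF}\tag{$WF$}
\partial_tf=-F\nu,\qquad F:=\Delta H+|A^\circ|^2H .
\end{equation}
Here $\nu$ is a unit normal, pointing inwards if the surface is embedded, $A$ is
the second fundamental form, and $H$ and $A^\circ$ are its trace and tracefree
part. We write $S_t$ for the surface at time $t$, $|S|$ for area, and
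\[
\W(S)=\frac14\int_SH^2\,dS,\qquad D(S)=\int_SF^2\,dS
\]
for the Willmore energy and the dissipation. A surface with $F=0$ is a
\emph{Willmore surface}.

Kuwert and Sch\"atzle \cite{KS01,KS02,KS04} proved that spheres with
$\W(S_0)\le8\pi$ flow smoothly to round spheres. Dall'Acqua, M\"uller, Sch\"atzle
and Spener \cite{DMSS} obtained smooth convergence under the same bound for tori of
revolution. Chill, Fa\v{s}angov\'a and Sch\"atzle \cite{CFS} proved convergence
near local minimisers, and Kuwert and Scheuer \cite{KSch} estimated the change of
area near round spheres.

Outside these regimes, two basic questions about the long-time behaviour have been
open. The first is whether the area remains bounded (see \cite[Section 1.4]{MBS}).
The energy is scale invariant and gives no direct control of size. The second is
whether a solution with $T=\infty$ must converge smoothly. Non-convergent solutions
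with energy above $8\pi$ are known \cite{Blatt,DMSS,MBS}, but they come from
topological obstructions that do not decide whether $T$ is finite. For discs with
clamped boundary, Blatt and Schlierf \cite{BS} recently found solutions with
$T=\infty$ and unbounded diameter. To our knowledge, no closed surface was known to
become singular at infinite time.

We answer the first question in the whole range $\W\le8\pi$.

\begin{theorem}\label{TM1}
Suppose that $S_t$ solves \eqref{WF} and $\W(S_0)\le8\pi$. Then
$\int_0^TD(S_t)^{1/2}\,dt<\infty$. As $t\nearrow T$, the area $|S_t|$ tends to a
positive finite limit, and $S_t$ converges in the Hausdorff distance and as a
measure. If $T=\infty$, exactly one of the following holds.
\begin{enumerate}
\item[(a)] After reparametrisation, $S_t$ converges smoothly to a Willmore surface.
\item[(b)] The genus is positive, $\max_{S_t}|A|\to\infty$, and the limit is a
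round sphere of multiplicity one.
\end{enumerate}
\end{theorem}

The area question above $8\pi$ is not decided here. The second question we settle
in the negative. Let $\xi_{g,1}$ be the Lawson surface of genus $g$ \cite{Lawson}.
Its energy is less than $8\pi$ \cite{Kusner}, and $\xi_{1,1}$ is the Clifford
torus, whose energy $2\pi^2$ is the least possible in positive genus \cite{MN}.

\begin{theorem}\label{TM2}
Let $g\ge1$. There are arbitrarily large $\mu>0$ with the following property. For
every $\kappa>0$ there is a solution of \eqref{WF} by embedded surfaces of genus
$g$ with $\W(S_0)<\W(\xi_{g,1})+\kappa$ and $T=\infty$, such that $S_t$ converges
in the Hausdorff distance to the unit sphere and, for some $C$,
\[
C^{-1}e^{\mu t}\le\max_{S_t}|A|\le Ce^{\mu t}\qquad\text{for all }t\ge0 .
\]
\end{theorem}

In particular, for tori there is no energy threshold above the minimum under which
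global solutions must converge smoothly.

Our area estimate resembles one used by Parkins and Wheeler \cite{PW} for
polyharmonic flows of curves. They add a multiple of the logarithm of length to a
scale-invariant curvature energy and obtain a monotone quantity. Control of length
then bounds the energy, and a continuity argument and a blowup criterion give
global existence. For \eqref{WF} it is the energy that is controlled, so the
exchange runs in the opposite direction. With $\W_*=\lim_{t\to T}\W(S_t)$, we show
that both quantities
\[
(\W(S_t)-\W_*)^\theta\pm c\log|S_t|
\]
are eventually nonincreasing. This rests on a lower bound for the scale-invariant
\emph{normalised dissipation} $|S|\,D(S)^{1/2}$.

\begin{proposition}\label{PN1}
For every $g\ge0$ and $\W_*<8\pi$ there are $\theta\in(0,\frac12]$ and $\delta>0$
such that every closed connected surface $S$ of genus $g$ with
$|\W(S)-\W_*|<\delta$ satisfies
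\[
|\W(S)-\W_*|^{1-\theta}\le|S|\,D(S)^{1/2}.
\]
\end{proposition}

The \L ojasiewicz--Simon inequality of \cite{CFS} holds near one fixed Willmore
surface. In Proposition \ref{PN1} only the energy is restricted, and curvature may
concentrate. Inequalities valid in the presence of bubbling were obtained for
second-order problems by Topping \cite{Topping} and by Malchiodi, Rupflin and Sharp
\cite{MRS}. That compactness below $8\pi$ is lost only through the M\"obius group
is an insight of \cite{KS04,KS12,BR}. We also use Simon's finite-dimensional
reduction \cite{Simon83} and, for Theorem \ref{TM2}, a topological shooting
argument of the kind used in \cite{AV}.

Section 2 collects the known results that we need. Section 3 proves an estimate for
graphs over a Willmore surface that is uniform under degenerating M\"obius
transformations. From it we derive Proposition \ref{PN1} in Section 4 and Theorem
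\ref{TM1} in Section 5. Theorem \ref{TM2} is proved in Section 6. The weighted
inequalities used throughout are in the Appendix.

\section{Preliminaries}

We write $a\approx b$ if $C^{-1}b\le a\le Cb$. The energy is invariant under
M\"obius transformations whose pole is off the surface. A normal variation $V\nu$
changes it at the rate $\frac12\int FV\,dS$. Along \eqref{WF}, for
$\psi\in C^1(\R^3)$,
\begin{equation}\label{evol}
\frac{d}{dt}\W=-\frac12D,\qquad
\frac{d}{dt}\int_{S_t}\psi\,dS=\int_{S_t}(H\psi-\partial_\nu\psi)F\,dS .
\end{equation}

\begin{lemma}[{\cite{LY,Simon93}, \cite[Appendix A]{KS04}}]\label{Mono}
Let $S$ be closed and connected with $\W(S)<8\pi$. Then $S$ is embedded and
$(\operatorname{diam}S)^2\approx|S|$. For every ball $B_s=B_s(Y_0)$ we have
$|S\cap B_s|\le Cs^2$ and
\begin{equation}\label{mono}
\frac{|S\cap B_s|}{s^2}+\frac1{2s^2}\int_{S\cap B_s}H\inner{\nu,Y-Y_0}\,dS
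\le\frac{\W(S)}4 .
\end{equation}
If $Y_0\in S$ and $s\le\operatorname{diam}S$, then $|S\cap B_s|\ge cs^2$.
\end{lemma}

For the last assertion, choose $k$ disjoint balls of radius $s/(8k)$ in $B_s$ with
centres on $S$. If $k$ is a large absolute constant, one of them carries little
energy. Apply to it Simon's inequality
$1\le C(\tau^{-2}|S\cap B_\tau|+\int_{S\cap B_\tau}H^2)$.

\begin{lemma}[Kuwert--Sch\"atzle]\label{KS}
There is $\varepsilon_0>0$ such that the following hold.
\begin{enumerate}
\item[(i)] \cite[Section 2]{KS01} If $S$ is closed and
$\int_{S\cap B_1}|A|^2\le\varepsilon_0$, then $\vn{A}_{L^\infty}$ and
$\vn{\nabla^2A}_{L^2}$ on $S\cap B_{1/2}$ are bounded in terms of $D(S)$.
\item[(ii)] \cite[Lemma 3.1]{KS04} A properly embedded Willmore surface in
$B_1\setminus\{0\}$, with $\int|A|^2<\infty$ and density less than $2$ at $0$,
extends smoothly across $0$ if its residue vanishes. This means that the first
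variation of $\W$ vanishes for compactly supported vector fields that are constant
near $0$.
\item[(iii)] \cite[Lemma 4.1]{KS04} Let $\Lambda$ be a noncompact properly embedded
connected Willmore surface with $\int|A|^2<\infty$ and density less than $2$ at
infinity. Then this density is $1$. The inversion of $\Lambda$ about any point off
$\Lambda$ closes up to a smooth Willmore surface of energy $\W(\Lambda)+4\pi$.
\item[(iv)] \cite[Theorem 3.5]{KS01}, \cite[Section 4]{KS02} Let $S_t$ solve
\eqref{WF}, with $\int_{S_t\cap B_s}|A|^2\le\varepsilon_0$ for
$\max\{0,t_1-s^4\}\le t\le t_1$. Then $|\nabla A|\le Cs^{-2}$ on
$S_{t_1}\cap B_{s/2}$. The constant is absolute if $t_1\ge s^4$. Otherwise it
depends on a bound for $\sum_{k\le3}s^k\vn{\nabla^kA}_{L^2(S_0\cap B_s)}$.
\item[(v)] \cite[Theorem 1.2]{KS02} If $T<\infty$, then $|A|$ is unbounded on
$[0,T)$.
\end{enumerate}
\end{lemma}

\begin{lemma}[\cite{Bryant,MN}]\label{Gap}
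A closed connected embedded Willmore surface that is not a round sphere has energy
at least $2\pi^2$, and at least $16\pi$ if its genus is zero.
\end{lemma}

\begin{lemma}[{\cite[Lemma 4.1]{CFS}}]\label{Conv}
Let $\Sigma$ be a closed Willmore surface. A solution of \eqref{WF} that starts
sufficiently close to $\Sigma$ in $C^2$ and satisfies $\W(S_t)\ge\W(\Sigma)$
throughout converges smoothly, after reparametrisation, to a Willmore surface.
\end{lemma}

\section{Fundamental estimates for graphs}

Fix a closed connected embedded Willmore surface $\Sigma$. Write
$X=(x,z)\in\R^2\times\R$ and $\DD_s=\{|x|<s\}$. After a similarity,
$\Sigma\cap\{|x|<3,\,|z|<3\}$ is a graph $z=h(x)$ with
\begin{equation}\label{normal}
h(0)=0,\qquad\nabla h(0)=0,\qquad\vn{h}_{C^2(\DD_3)}\le10^{-2}.
\end{equation}
We use $x$ as a coordinate on this part of $\Sigma$. Fix a smooth transversal
vector field $N$ along $\Sigma$ with $N=e_3$ on $\DD_2$. Derivatives and integrals
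on $\Sigma$ refer to a fixed metric that equals $dx^2$ on $\DD_2$. Put $r=|x|$ on
$\DD_1$ and $r=1$ elsewhere, and let $|v|_k^2=\sum_{i\le k}|\nabla^iv|^2$. For
$s\in(0,1]$ set $\sigma=s+r$ and
\[
[v]_s=\sup_\Sigma\big(|v|_1+\sigma|\nabla^2v|\big),\qquad
\vn v_0^2=\int|v|_2^2,\qquad \vn v_\pm^2=\int\sigma^{\pm1}|v|_2^2 .
\]
\emph{All constants in this section are independent of $s$.}

For $v$ small in $C^1$ let $\Sigma_v=\{X+v(X)N(X):X\in\Sigma\}$, and let $\nu_v$ be
its unit normal with $\inner{N,\nu_v}>0$. Put $E(v)=\W(\Sigma_v)$ and $Q=E''(0)$.
The integrand of $E$ is a polynomial of degree two in $\nabla^2v$, with
coefficients smooth in $(X,v,\nabla v)$. For $\bar v$ small in $C^2$ and $w$ small
in $C^1$, Taylor's formula therefore gives
\begin{multline}\label{taylor}
|E'(\bar v+w)\varphi-E'(\bar v)\varphi-Q(w,\varphi)|\\
\le C\int\Big[\big(\vn{\bar v}_{C^2}+|w|_1\big)|w|_2|\varphi|_2
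+|w|_2^2|\varphi|_1\Big].
\end{multline}

The form $Q$ belongs to a self-adjoint elliptic operator of order four. Let $K$ be
its finite-dimensional kernel and $K^\perp$ the $L^2$-orthogonal complement. The
functional $E$ and its Euler--Lagrange operator $C^{4,\alpha}\to C^{0,\alpha}$ are
analytic near $0$. As in \cite{Simon83,CFS}, the implicit function theorem gives an
analytic family $v_p\in p+K^\perp$, defined for small $p\in K$, such that
\[
\vn{v_p-p}_{C^4}\le C|p|^2,\qquad
E'(v_p)\varphi=\int\nabla\Gamma(p)\,\varphi,\qquad\text{where }\Gamma(p):=E(v_p).
\]
Here $\nabla\Gamma(p)\in K$. By \L ojasiewicz's inequality there is
$\theta\in(0,\frac12]$ with
\begin{equation}\label{loj}
|\Gamma(p)-\Gamma(0)|^{1-\theta}\le C|\nabla\Gamma(p)| .
\end{equation}

For $\varphi\in W^{2,2}(\Sigma)$ let $\ell_\varphi$ be the affine function of $x$
for which $\varphi-\ell_\varphi$ and its gradient have mean zero on $\DD_s$. Define
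\[
\NN_s(v)=\sup\{E'(v)\varphi:\ \ell_\varphi=0,\ \vn\varphi_-\le1\}.
\]

\begin{proposition}\label{Key}
There is $\delta_0>0$ such that the following holds. Let $v\in C^2(\Sigma)$ satisfy
$[v]_s\le\delta_0$, and let $p$ be its projection onto $K$. Then
\begin{equation}\label{key}
\vn{v-v_p}_++|\nabla\Gamma(p)|\le C\NN_s(v).
\end{equation}
If also $\NN_s(v)\le s^{1/2}$, then
$|E(v)-E(0)|^{1-\theta}\le Cs^{-1/2}\NN_s(v)$.
\end{proposition}

\begin{proof}
Put $w=v-v_p\in K^\perp$, so that $|p|+[w]_s\le C\delta_0$. With $\bar v=v_p$, the
right side of \eqref{taylor} is at most
$C\delta_0\int|w|_2(|\varphi|_2+\sigma^{-1}|\varphi|_1)$. If $\ell_\varphi=0$,
Lemma \ref{Hardy}(ii) then yields
\begin{equation}\label{key1}
\Big|Q(w,\varphi)+\int\nabla\Gamma(p)\,\varphi\Big|
\le C\big(\NN_s(v)+\delta_0\vn w_+\big)\vn\varphi_- .
\end{equation}

We use rigid motions to remove the restriction on $\varphi$. Let $Z$ lie in the
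span of the vertical translation and the infinitesimal rotations about the two
horizontal axes. Put $\zeta_{Z,p}=\inner{Z,\nu_{v_p}}/\inner{N,\nu_{v_p}}$, with
$Z$ evaluated on $\Sigma_{v_p}$. Invariance of $\W$ gives
\[
E'(v_p)\zeta_{Z,p}=0,\qquad\zeta_{Z,0}\in K,
\]
and we have $\vn{\zeta_{Z,p}-\zeta_{Z,0}}_{C^2}\le C|p||Z|$. On $\DD_2$, with
$u=h+v_p$, these functions are spanned by $1$ and $x_i+u\,\partial_iu$, $i=1,2$. By
\eqref{normal}, the map $Z\mapsto\ell_{\zeta_{Z,p}}$ is thus an isomorphism onto
the affine functions, with uniformly bounded inverse. Given any $\varphi$, Lemma
\ref{Hardy}(ii) provides $Z$ with $|Z|\le C\vn\varphi_-$ and
$\ell_{\varphi-\zeta_{Z,p}}=0$. Since $\sigma^{-1}\le r^{-1}$ is integrable,
\[
\vn{\zeta_{Z,p}}_-\le C\vn\varphi_-,\qquad
|Q(w,\zeta_{Z,p})|\le C\delta_0\vn w_+\vn\varphi_- .
\]
Applying \eqref{key1} to $\varphi-\zeta_{Z,p}$ shows that \eqref{key1} holds for
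all $\varphi$.

Take for $\varphi\in K^\perp$ the function given by Lemma \ref{Dual}. For small
$\delta_0$ we obtain $\vn w_+\le C\NN_s(v)$. Taking $\varphi=\nabla\Gamma(p)$ then
completes the proof of \eqref{key}.

Finally, $E'(v_p)w=0$. Integrating \eqref{taylor} along the segment from $v_p$ to
$v$ gives
\[
|E(v)-\Gamma(p)|\le C\vn w_0^2\le Cs^{-1}\vn w_+^2\le Cs^{-1}\NN_s(v)^2 .
\]
Together with \eqref{loj} and \eqref{key}, this proves the last claim.
\end{proof}

The weights were chosen for the sake of the next estimate.

\begin{lemma}\label{Mobius}
Let $v$ be smooth with $[v]_s\le\delta_0$. Let $S=M(\Sigma_v)$, where $M$ is a
M\"obius transformation whose conformal factor satisfies
$\rho\le C_1s\sigma^{-2}$ on $\Sigma_v$. Then
\[
\NN_s(v)\le CC_1^2s^{1/2}D(S)^{1/2}.
\]
\end{lemma}

\begin{proof}
Orient $S$ by the image of $\nu_v$. M\"obius invariance gives
\begin{equation}\label{transfer}
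2E'(v)\varphi=\int_SF\,\rho\,\varphi\,\inner{N,\nu_v}\,dS .
\end{equation}
The area element of $S$ is at most $C\rho^2$ times that of $\Sigma$. If
$\ell_\varphi=0$ and $\vn\varphi_-\le1$, then $|\varphi|\le C\sigma^{3/2}$ by Lemma
\ref{Hardy}(ii). Hence
\[
|E'(v)\varphi|^2\le CD(S)\int\rho^4\varphi^2\le CC_1^4D(S)\,s^4\int\sigma^{-5}
\le CC_1^4sD(S).\qedhere
\]
\end{proof}

\section{The Normalised Dissipation}

Consider closed connected surfaces $S_j$ of a fixed genus $g$ with
\begin{equation}\label{PS}
|S_j|=4\pi,\qquad\sup_j\W(S_j)<8\pi,\qquad D(S_j)\to0 .
\end{equation}
By Gauss--Bonnet, $\int_{S_j}|A|^2$ is bounded. We pass to subsequences without
comment.

\begin{lemma}\label{Limits}
Let either $\tau_j\to0$ or $\tau_j=1$, and let
$\operatorname{dist}(Y_j,S_j)\le C\tau_j$. Then $(S_j-Y_j)/\tau_j$ converges with
multiplicity one to a smooth connected properly embedded Willmore surface
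$\Lambda$. The convergence holds as measures, locally in the Hausdorff distance,
and locally in $C^2$ away from the finitely many points where $|A|^2dS$
concentrates. If $\tau_j\to0$, then $\Lambda$ is a plane or
$\W(\Lambda)\ge2\pi^2-4\pi$. If $\tau_j=1$, then $\Lambda$ is a unit sphere or
$\W(\Lambda)\ge2\pi^2$.
\end{lemma}

\begin{proof}
The rescaled dissipation is $\tau_j^4D(S_j)\to0$. By Lemmas \ref{Mono} and
\ref{KS}(i), away from finitely many points the rescaled surfaces are locally
unions of boundedly many graphs that are bounded in $W^{4,2}$. These converge in
$C^2$ to Willmore graphs, which are smooth by elliptic regularity. The area bounds
of Lemma \ref{Mono} give convergence of measures and local Hausdorff convergence
across the exceptional points.

Inequality \eqref{mono} passes to the limit for almost every $s$. Since the limit
has $H\in L^2$, its second term tends to zero both as $s\to0$ and as $s\to\infty$.
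All densities of the limit, including that at infinity, are therefore less than
$2$. In particular there is locally only one sheet.

Let $V$ be a vector field that is constant near an exceptional point and supported
in a small ball about it. The first variation of $\W$ along $V$ is an integral over
$\operatorname{spt}\nabla V$ that involves at most two derivatives of the surface,
so it passes to the limit. On the rescaled surfaces it equals
$\frac12\int F\inner{V,\nu}\to0$. By Lemma \ref{KS}(ii), $\Lambda$ is smooth.

If $\tau_j=1$, then $\Lambda$ is closed and connected with area $4\pi$. If
$\tau_j\to0$, every component is noncompact, because the rescaled surfaces are
connected and their diameters diverge. By Lemma \ref{KS}(iii) each component has
density $1$ at infinity, so there is only one. Lemmas \ref{KS}(iii) and \ref{Gap}
give the energy bounds.
\end{proof}

\begin{proposition}\label{Structure}
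Assume \eqref{PS}. There are a Willmore surface $\Sigma$ as in Section 3, numbers
$s_j\in(0,1]$ and M\"obius transformations $M_j$ such that
\[
S_j=M_j(\Sigma_{v_j}),\qquad[v_j]_{s_j}\to0,
\]
and the conformal factor of $M_j$ on $\Sigma_{v_j}$ is at most $Cs_j(s_j+r)^{-2}$.
Moreover, after translations, either $S_j$ converges in $C^2$ to a Willmore
surface, or $g\ge1$ and $S_j$ converges as a measure to a unit sphere.
\end{proposition}

\begin{proof}
If the curvature is bounded, Lemma \ref{Limits} gives the first alternative, with
$s_j=1$ and similarities $M_j$. Assume therefore that
$\lambda_j:=1/\max_{S_j}|A|\to0$.

\emph{Step 1: there is only one bubble.}
Call two rescalings independent if
$\tau_j/\tau_j'+\tau_j'/\tau_j+|Y_j-Y_j'|/\tau_j\to\infty$. The limits of pairwise
independent rescalings are exhausted by asymptotically disjoint parts of $S_j$, so
the sum of their energies is less than $8\pi$. Rescaling by $\lambda_j$ at a point
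of maximal curvature gives a nonflat limit $\Lambda$. Since
\[
4\pi+2(2\pi^2-4\pi)>8\pi,
\]
the limit at scale one is a unit sphere, and every noncompact limit independent of
$\Lambda$ is a plane.

Translate so that $S_j/\lambda_j\to\Lambda$ with $0\notin\Lambda$. Then
$|Y||A(Y)|\le C$ on $S_j$. Otherwise, rescaling by $1/|A|$ at a maximum point of
$|Y||A|$ would give a nonflat limit independent of $\Lambda$. Consequently, for
$\lambda_j\ll\tau_j\ll1$, the surfaces $S_j/\tau_j$ subconverge in
$C^2_{\rm loc}(\R^3\setminus\{0\})$ to planes through $0$. In the same sense $S_j$
converges to a unit sphere through $0$.

\emph{Step 2: inversion.}
Put $s_j=C_0\lambda_j$, $M_j(X)=s_jX/|X|^2$ and $S_j'=M_j(S_j)$. By Lemma
\ref{KS}(iii), $\Sigma=\{C_0Y/|Y|^2:Y\in\Lambda\}\cup\{0\}$ is a smooth embedded
Willmore surface. After a rotation, and for large $C_0$, it satisfies
\eqref{normal}. It is not round and has energy below $8\pi$, so its genus is
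positive. By Step 1, $|X|\ge cs_j$ on $S_j'$, and with multiplicity one:
\begin{enumerate}
\item[(i)] $S_j'\to\Sigma$ in the Hausdorff distance and in
$C^2_{\rm loc}(\R^3\setminus\{0\})$;
\item[(ii)] whenever $cs_j\le\tau_j\to0$, the surfaces $S_j'/\tau_j$ subconverge to
a plane in $C^2_{\rm loc}(\R^3\setminus\{0\})$.
\end{enumerate}
Call the angle between a tangent plane and the horizontal its \emph{tilt}. Fix a
small $\delta>0$. By (ii) there is $a\in(0,\delta)$ such that $|X||A|\le\delta$ on
$S_j'\cap B_a$ for large $j$. We may also assume that the tilt of $\Sigma$ in $B_a$
is less than $\delta/2$.

\emph{Step 3: for large $j$ the tilt of $S_j'$ in $B_a$ is less than $\delta$.}
Suppose not, and let $\tau=\tau_j$ be the largest value of $|X|$ at which the tilt
reaches $\delta$ in $B_a$. By (i), $\tau\to0$. By (ii), $S_j'/\tau$ converges to
the graph of an affine function $\ell$ with $|\nabla\ell|=\tan\delta$.

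The horizontal projection of $S_j'\cap\{2\tau\le|x|\le a/2,\ |z|\le a/2\}$ is a
covering of an annulus, and by (i) it has one sheet. Thus, outside the cylinder
$\{|x|<2\tau,\ |z|<a/2\}$, the surface $S_j'$ is the graph of a function $v_j$ over
$\Sigma\setminus\DD_{2\tau}$. Also $v_j(\tau\,\cdot)/\tau\to\ell$ in
$C^2(\DD_7\setminus\DD_3)$. Use a cutoff at scale $\tau$ to define $\tilde v_j$ on
$\Sigma$, equal to $\tau\ell(x/\tau)$ on $\DD_{3\tau}$ and to $v_j$ outside
$\DD_{4\tau}$. Then
\[
[\tilde v_j]_\tau\le C\delta\le\delta_0,\qquad\sup|\tilde v_j|\to0,\qquad
\tau\sup_{\DD_{6\tau}}|\nabla^2(h+\tilde v_j)|\to0 .
\]

We estimate $\NN_\tau(\tilde v_j)$, using the norms of Section 3 with $s=\tau$. Let
$\ell_\varphi=0$ and $\vn\varphi_-\le1$. Let $\chi$ be a cutoff at scale $\tau$
that equals $1$ on $\DD_{5\tau}$ and is supported in $\DD_{6\tau}$. In the chart,
the integrand of $E$ is a homogeneous quadratic form in $\nabla^2(h+v)$ whose
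coefficients depend only on $\nabla(h+v)$. Hence, by Lemma \ref{Hardy}(ii),
\[
|E'(\tilde v_j)(\chi\varphi)|\le o(1)\int_{\DD_{6\tau}}
\big(\tau^{-1}|\nabla^2(\chi\varphi)|+\tau^{-2}|\nabla(\chi\varphi)|\big)
=o(\tau^{1/2}).
\]
On the support of $1-\chi$, the graph of $\tilde v_j$ lies in $S_j'$, and the
conformal factor of $M_j$ is $s_j/|X|^2\le C\tau(\tau+r)^{-2}$. The proof of Lemma
\ref{Mobius} gives
\[
|E'(\tilde v_j)((1-\chi)\varphi)|\le C\tau^{1/2}D(S_j)^{1/2}.
\]
So $\NN_\tau(\tilde v_j)=o(\tau^{1/2})$.

The projections $p_j$ of $\tilde v_j$ onto $K$ tend to zero. Lemma \ref{Hardy}(i)
and Proposition \ref{Key} give
\[
\tau^{-2}\int_{\DD_\tau}|\nabla\tilde v_j-\nabla v_{p_j}|^2
\le C\tau^{-1}\vn{\tilde v_j-v_{p_j}}_+^2\to0 .
\]
This is impossible, since $|\nabla\tilde v_j|=\tan\delta$ on $\DD_\tau$ and
$v_{p_j}\to0$ in $C^1$.

\emph{Step 4: conclusion.}
The covering argument now applies over the whole disc, so $S_j'=\Sigma_{v_j}$. In
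particular $g\ge1$. On $S_j'$ we have $s_j+r\le C|X|$. This gives the bound on the
conformal factor and, with Steps 2 and 3, $\limsup[v_j]_{s_j}\le C\delta$. Since
$\delta$ was arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PN1}]
Suppose that the claim fails for $\theta=\delta=1/j$ for every $j\ge2$. After
scaling we obtain surfaces with $|S_j|=4\pi$, $\W(S_j)\to\W_*$ and
\[
4\pi D(S_j)^{1/2}<|\W(S_j)-\W_*|^{1-1/j}.
\]
In particular $\W(S_j)\ne\W_*$, and \eqref{PS} holds for large $j$. Proposition
\ref{Structure}, Lemma \ref{Mobius} and Proposition \ref{Key} give a fixed
$\theta>0$ with
\[
|\W(S_j)-\W(\Sigma)|^{1-\theta}\le CD(S_j)^{1/2}.
\]
Hence $\W(\Sigma)=\W_*$, and the two inequalities are incompatible for large $j$.
\end{proof}

\section{Global analysis}

\begin{proof}[Proof of Theorem \ref{TM1}]
If $D(S_t)=0$ at some time, the solution is stationary from then on and there is
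nothing to prove. Otherwise $\W(S_t)$ decreases strictly to a limit $\W_*<8\pi$.
For $t$ near $T$, Proposition \ref{PN1} and \eqref{evol} give
\[
-\frac{d}{dt}(\W-\W_*)^\theta\ge\frac\theta2\,\frac{D^{1/2}}{|S_t|},\qquad
\Big|\frac{d}{dt}\log|S_t|\Big|\le\sqrt{32\pi}\,\frac{D^{1/2}}{|S_t|}.
\]
This is the monotonicity announced in the introduction. It shows that
$D^{1/2}/|S_t|$ is integrable and that $\log|S_t|$ has a finite limit. Hence
$\int_0^TD^{1/2}\,dt<\infty$.

By \eqref{evol} again,
$|\frac{d}{dt}\int_{S_t}\psi\,dS|\le C\vn\psi_{C^1(\R^3)}D^{1/2}$. So the area
measures converge, uniformly on test functions with $\vn\psi_{C^1}\le1$. The
diameter bound and the lower area bound of Lemma \ref{Mono} then give Hausdorff
convergence of $S_t$ to the support of the limit measure.

Let $T=\infty$. Choose $t_j\to\infty$ with $D(S_{t_j})\to0$, and apply Proposition
\ref{Structure} after scaling to area $4\pi$. The scale factors converge. In the
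first alternative, the $C^2$ limit has energy $\W_*$ and Lemma \ref{Conv} gives
(a). In the second, the genus is positive and the limit measure is that of a round
sphere. If $\max|A|$ were bounded along some sequence of times tending to infinity,
those surfaces would subconverge to the sphere in $C^1$ with multiplicity one. They
would then have genus zero. So (b) holds.
\end{proof}

\section{Blowup at infinite time}

We now prove Theorem \ref{TM2}. The solution will be close to the inversion of a
Lawson surface about a point whose distance from that surface decays exponentially.

\subsection*{The reference surface}
Let $G$ be the group generated by the reflections $x_1\mapsto-x_1$ and
$x_2\mapsto-x_2$. The surface $\xi_{g,1}\subset\mathbb S^3$ has two orthogonal
mirror spheres, and it crosses their common circle orthogonally in $2g+2$ points
\cite{Lawson,KaW}. It meets the polar circle in four points, which are fixed by a
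rotational symmetry of order $g+1$. The Hopf differential vanishes to order at
least $g-1$ at each of these four points and has $4g-4$ zeros in total. So none of
the $2g+2$ points is umbilic.

Project stereographically from a point of the common circle off the surface, and
apply a similarity. We obtain a $G$-invariant Willmore surface $\Sigma$ satisfying
\eqref{normal} that crosses the $z$-axis orthogonally at $q_0=0$ and at two further
points $q_1,q_2$. Moreover $h=h_2+O(|x|^4)$, where the quadratic form $h_2$ is not
a multiple of $|x|^2$. We choose $N$ and the auxiliary metric to be $G$-symmetric.

The form $Q$ is nonnegative, and its kernel consists of the variations induced by
conformal Killing fields. This is due to Weiner \cite{Weiner} for $g=1$ and to
Kusner and Wang \cite{KuW} in general. Put
\[
\HH=\{v\in W^{2,2}(\Sigma):\ v\text{ is $G$-invariant},\ v(q_0)=v(q_1)=v(q_2)=0\}.
\]
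By averaging, a $G$-invariant element of $K$ comes from a $G$-invariant conformal
Killing field. Such a field is determined by its restriction to the axis, which is
$e_3$ times a quadratic polynomial in $z$. Hence $K\cap\HH=\{0\}$, and G\aa rding's
inequality gives
\begin{equation}\label{coercive}
Q(v,v)\ge c\vn v_0^2\qquad(v\in\HH).
\end{equation}

\subsection*{The linear problem}
The inversion $M_0(X)=2(X+e_3)/|X+e_3|^2-e_3$ maps the upper half-space to the unit
ball $B$. On the plane $\{(\xi,0):\xi\in\R^2\}$ its conformal factor is
$\rho_0=2\inner\xi^{-2}$, where $\inner\xi^2=1+|\xi|^2$. Define
\begin{gather*}
\VV=\{w\in W^{2,2}_{\rm loc}(\R^2):\ w\text{ is $G$-invariant},\ w(0)=0,\
\nabla^2w\in L^2\},\\
\PP=\operatorname{span}\{1,|\xi|^2,h_2\},\qquad\XX=\PP\oplus\VV .
\end{gather*}
The norm on $\VV$ is $\vn{\nabla^2w}_{L^2}=\vn{\Delta w}_{L^2}$. For $U,U'\in\XX$
with $\VV$-components $w,w'$, put
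\[
Q_\infty(U,U')=\int_{\R^2}\Delta w\,\Delta w',\qquad
(U,U')=\int_{\R^2}\rho_0^4\,UU' .
\]
Lemma \ref{Even} gives $|w|\le C|\xi|\vn w_\VV$. So $\XX$ embeds compactly and
densely in the $G$-invariant part of $L^2(\rho_0^4)$. The form $Q_\infty$ therefore
has an orthonormal basis of eigenfunctions $U_i$, with eigenvalues
\[
0=\mu_1=\mu_2=\mu_3<\mu_4\le\mu_5\le\dots\to\infty .
\]
They solve $\Delta^2U_i=\mu_i\rho_0^4U_i$. Let $w_i$ be the $\VV$-component of
$U_i$. Interior estimates on discs of radius $\inner\xi/2$ give
\begin{equation}\label{symbol}
|\nabla^kU_i|\le C_{i,k}\inner\xi^{2-k},\qquad
|\nabla^kw_i|\le C_{i,k}\inner\xi^{1-k}\qquad(k\ge0).
\end{equation}

Let $\beta(U)$ be the coefficient of $h_2$ in $U$. This nonzero functional is
continuous on $\XX$. It is not continuous in $L^2(\rho_0^4)$, because it vanishes
on compactly supported functions. Since eigenfunction expansions converge in $\XX$,
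we have $\beta(U_i)\ne0$ for infinitely many $i$. Fix such an index $m\ge4$, choose
the sign of $U_m$ so that $\beta_*:=\beta(U_m)>0$, and put $\mu=\mu_m$.

\subsection*{Controlled surfaces}
For $i\le m$, define $\Phi_i$ on the unit sphere by
$\Phi_i(M_0(\xi,0))=\rho_0U_i(\xi)$, and extend it homogeneously of degree zero. It
is bounded, and continuous off the axis. For an embedded surface $S$ enclosing a
region $\Omega$, set
\[
a_i=\int_B\Phi_i-\int_\Omega\Phi_i,\qquad
\RR=4\big(\W(S)-\W(\Sigma)\big)-\sum_{i\le m}\mu_ia_i^2 .
\]
Approximating $\Phi_i$ by continuous functions shows that along \eqref{WF}
\begin{equation}\label{aevol}
a_i'=-\int_{S_t}F\,\Phi_i\,dS .
\end{equation}

Let $L$ be a large constant, to be fixed in Lemma \ref{Improve}, and let $n>0$ be
small. We call $S$ \emph{$n$-controlled} if $S=M(\Sigma_v)$, where $v\in\HH$ is
smooth, $M(X)=be_3+RM_0(X/\lambda)$, and
\begin{equation}\label{control}
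\tfrac12\beta_*n\le\lambda\le2\beta_*n,\qquad
|R-1|+|b|+\vn v_0\le Ln,\qquad[v]_\lambda\le n^{1/4}.
\end{equation}
From now on $s=\lambda$, and constants may depend on $L$ unless stated otherwise.
On $\Sigma_v$ we have $|X+\lambda e_3|\approx\sigma$. So the conformal factor
$\rho$ and the image point $Y=M(X)$ satisfy
\begin{equation}\label{scales}
\rho\approx\lambda\sigma^{-2},\qquad n+|Y+e_3|\approx\lambda/\sigma .
\end{equation}
The pole $-\lambda e_3$ lies below the graph, so $M$ carries $\nu_v$ to the inward
normal.

Let $\chi$ be a radial cutoff at scale $\sqrt\lambda$, equal to $1$ on
$\DD_{\sqrt\lambda}$ and supported in $\DD_{2\sqrt\lambda}$. To $S$ we associate
\[
U=P_{R,b}+\lambda h_2+w\in\XX,\qquad w(\xi)=\lambda^{-1}(\chi v)(\lambda\xi),
\]
where $P_{R,b}=-\frac12\big[(R-1)(1+|\xi|^2)+b(1-|\xi|^2)\big]$. The function
$\rho_0P_{R,b}$ is the first-order inward displacement of the sphere
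$\partial B_R(be_3)$ from $\partial B$. Note that $\beta(U)=\lambda$.

In the other direction, for $w'\in\VV$ put $w'^\sharp(x)=\lambda\chi(x)w'(x/\lambda)$,
which lies in $\HH$. By Lemma \ref{Even}, the maps $v\mapsto w$ and
$w'\mapsto w'^\sharp$ are bounded uniformly in $\lambda$. In particular
$\vn U_\XX\le Cn$.

For $\varphi\in\HH$, estimate \eqref{taylor} and Lemma \ref{Even} give
\begin{equation}\label{quad}
\begin{gathered}
E'(v)\varphi=Q(v,\varphi)+O(n^{1/4}\vn v_0\vn\varphi_0),\\
4\big(\W(S)-\W(\Sigma)\big)=2Q(v,v)+O(n^{1/4}\vn v_0^2).
\end{gathered}
\end{equation}
In particular $0\le\W(S)-\W(\Sigma)\le Cn^2$. The Willmore integrand of a graph $u$
is $\frac14(\Delta u)^2$ plus a quadratic form in $\nabla^2u$ whose coefficients
vanish to second order at $\nabla u=0$. Since $|\nabla h|\le Cr$, Lemma \ref{Even}
also gives
\begin{equation}\label{flat}
2Q(\varphi_1,\varphi_2)=\int\Delta\varphi_1\,\Delta\varphi_2
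+O(\lambda\vn{\varphi_1}_0\vn{\varphi_2}_0)
\end{equation}
for $\varphi_1,\varphi_2\in\HH$ with
$\operatorname{spt}\varphi_2\subset\DD_{2\sqrt\lambda}$.

\begin{lemma}\label{Linear}
For small $n$, every $n$-controlled surface satisfies, for $i\le m$,
\begin{align}
a_i&=(U,U_i)+O(n^{5/4}),\label{lin1}\\
\int_SF\,\Phi_i\,dS&=\mu_ia_i+O\big(n^{1/4}(n+D^{1/2})\big),\label{lin2}\\
D&\ge\sum_{i\le m}\mu_i^2a_i^2+\mu\RR-Cn^{1/4}(n^2+D).\label{lin3}
\end{align}
\end{lemma}

\begin{proof}
\emph{Step 1: $v$ is concentrated near the origin.}
Let $p$ be the projection of $v$ onto $K$. It is $G$-invariant. Since
$K\cap\HH=\{0\}$, $v(q_i)=0$ and $W^{2,1}\subset C^0$,
\[
|p|\le C\sum_i|v_p(q_i)|\le C\vn{v-v_p}_{W^{2,1}}\le C\vn{v-v_p}_+ .
\]
Proposition \ref{Key} and Lemma \ref{Mobius} now give the first estimate below. The
other two follow from it, using $\sigma\ge\lambda$ and \eqref{cut}:
\begin{equation}\label{tail}
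\vn v_+\le Cn^{1/2}D^{1/2},\qquad\vn v_0\le CD^{1/2},\qquad
\vn{(1-\chi)v}_0\le Cn^{1/4}D^{1/2}.
\end{equation}

\emph{Step 2: comparison with the sphere.}
Let $S^\flat$ be the part of $S$ corresponding to $\DD_{2\sqrt\lambda}$. By
\eqref{scales}, the rest of $S$ has area $O(n)$. Put $u=h+v$ and
$\hat u(\xi)=u(\lambda\xi)/\lambda$. For $|\xi|\le2\lambda^{-1/2}$ we have
$|\nabla\hat u|\le Cn^{1/4}$, and $\hat u(0)=0$.

Consider the map $(\xi,z)\mapsto M(\lambda\xi,\lambda z)$ for such $\xi$ and for
$|z|\le|\hat u(\xi)|$. Its conformal factor is $\rho_0(\xi)(1+O(n^{1/4}))$, and its
value is within $Cn^{1/4}\inner\xi^{-1}$ of $M_0(\xi,0)$. At such distances
$|\nabla\Phi_i|\le C\inner\xi$, by \eqref{symbol}. Hence
\begin{equation}\label{phi}
\Phi_i(M(\lambda\xi,\lambda z))=\rho_0U_i(\xi)+O(n^{1/4}).
\end{equation}
On $S^\flat$ we likewise have $dS=\rho_0^2(1+O(n^{1/4}))\,d\xi$ and
$\nu=-M_0(\xi,0)+O(n^{1/4})$.

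Define $\hat F=F/\rho_0$ for $|\xi|<2\lambda^{-1/2}$, using $\xi$ as a coordinate
on $S^\flat$, and $\hat F=0$ elsewhere. Then
\begin{equation}\label{Fhat}
(\hat F,\hat F)\le(1+Cn^{1/4})D,\qquad
\int_SF\,\Phi_i\,dS=(\hat F,U_i)+O(n^{1/4}D^{1/2}).
\end{equation}

\emph{Step 3: proof of \eqref{lin1}.}
By homogeneity, $\int_B\Phi_i-\int_{B_R(be_3)}\Phi_i=(P_{R,b},U_i)+O(n^2)$. The
complement of the cylinder $\{|x|<1,\,|z|<1\}$ is mapped by $M$ to a set of volume
$O(n^3)$. Inside the cylinder, $B_R(be_3)$ and $\Omega$ correspond to $\{z>0\}$ and
$\{z>u\}$. Thus
\[
\int_{B_R(be_3)}\Phi_i-\int_\Omega\Phi_i
=\int_{\DD_1}\int_0^{u(x)}(\Phi_i\circ M)\,\rho^3\,dz\,dx+O(n^3).
\]
Since $|u|\le C(r^2+nr)$, the region $|x|\ge\sqrt\lambda$ contributes $O(n^2)$. In
the remaining region,
$\hat u=\lambda h_2+w+O(n^2|\xi|^2)=O(n\inner\xi^2)$. The function
$\rho_0^3\inner\xi^2$ is integrable, and its integral over $|\xi|>\lambda^{-1/2}$
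is $O(n)$. By \eqref{phi}, this region contributes
$(\lambda h_2+w,U_i)+O(n^{5/4})$.

\emph{Step 4: the linearised equation.}
We claim that
\begin{equation}\label{weak}
(\hat F,U')=Q_\infty(U,U')+O(n^{1/4}D^{1/2}\vn{U'}_\XX)\qquad(U'\in\XX).
\end{equation}
For $U'=1\pm|\xi|^2$ this follows from Step 2 and the identities
\[
\int_SF\inner{Y,\nu}\,dS=\int_SF\inner{e_3,\nu}\,dS=0,
\]
which express the invariance of $\W$ under dilations and translations.

For $U'=h_2$, let $\zeta\in K$ be induced by the vector field $-X$. On $\DD_2$ we
have $\zeta=x\cdot\nabla h-h=h_2+O(r^4)$. The function $\rho\zeta/\lambda$ is
bounded, so \eqref{transfer} and Step 2 give
\[
(\hat F,h_2)=2\lambda^{-1}E'(v)\zeta+O(n^{1/4}D^{1/2}).
\]
Now $Q(v,\zeta)=0$ and $|\zeta|_1\le Cr$. By \eqref{taylor}, Lemma \ref{Hardy}(i)
and \eqref{tail},
\[
|E'(v)\zeta|\le C\int\big(|v|_1|v|_2+r|v|_2^2\big)\le C\vn v_+^2
\le C\vn v_0\vn v_+\le Cn^{3/2}D^{1/2}.
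\]

Finally let $U'=w'\in\VV$ have norm one. Then
\[
(\hat F,w')\doteq2E'(v)w'^\sharp\doteq2Q(v,w'^\sharp)
\doteq\int\Delta v\,\Delta w'^\sharp\doteq Q_\infty(w,w'),
\]
where $\doteq$ denotes equality up to $O(n^{1/4}D^{1/2})$. The first relation uses
\eqref{transfer}, Step 2 and $|w'|\le C|\xi|$. The next two are \eqref{quad} and
\eqref{flat}, with $\vn v_0\le CD^{1/2}$. In the last, the integrands agree on
$\DD_{\sqrt\lambda}$ after scaling. Outside that disc, the $L^2$ norms of
$\nabla^2v$ and $\nabla^2(\chi v)$ are $O(n^{1/4}D^{1/2})$ by \eqref{tail}. This
proves \eqref{weak}. Taking $U'=U_i$ and using \eqref{Fhat} and \eqref{lin1} gives
\eqref{lin2}.

\emph{Step 5: proof of \eqref{lin3}.}
Let $\perp$ denote the orthogonal projection off $U_1,\dots,U_m$. In this step we
omit errors of size $O(n^{1/4}(n^2+D))$. By \eqref{quad}, \eqref{tail} and
\eqref{flat}, $4(\W(S)-\W(\Sigma))$ equals $Q_\infty(U,U)$. So by \eqref{lin1},
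$\RR$ equals $Q_\infty(U^\perp,U^\perp)$. Using \eqref{weak} and
$\mu(U^\perp,U^\perp)\le Q_\infty(U^\perp,U^\perp)$,
\[
(\hat F^\perp,\hat F^\perp)\ge2\mu(\hat F,U^\perp)-\mu^2(U^\perp,U^\perp)
\ge\mu Q_\infty(U^\perp,U^\perp).
\]
Also $(\hat F,U_i)^2$ equals $\mu_i^2a_i^2$ for $i\le m$. Adding these relations
and using \eqref{Fhat} gives \eqref{lin3}.
\end{proof}

Define $y\in\R^m$ by $y_i=a_i/n-\delta_{im}$. The next lemma shows that $y$ and
$\RR$ determine the size of the handles.

\begin{lemma}\label{Improve}
If $\varepsilon>0$ is small, $L$ is large and $n\le n_0(\varepsilon,L)$, then every
$n$-controlled surface with $|y|\le3\varepsilon$ and $\RR\le\varepsilon n^2$
satisfies
\[
\tfrac23\beta_*n\le\lambda\le\tfrac32\beta_*n,\qquad
|R-1|+|b|+\vn v_0\le\tfrac12Ln .
\]
\end{lemma}

\begin{proof}
In this proof $C$ is independent of $L$ and $\varepsilon$, and $o(1)$ refers to
$n\to0$. The hypotheses and \eqref{quad} give
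$2Q(v,v)\le(\mu+C\varepsilon+o(1))n^2$. By Lemma \ref{Even},
$\chi(\lambda\,\cdot)w_m\to w_m$ in $\VV$. So \eqref{flat} and \eqref{lin1} give
\[
2Q(w_m^\sharp,w_m^\sharp)=\mu+o(1),\qquad
2Q(v,w_m^\sharp)=Q_\infty(U,U_m)+o(n)\ge(\mu-C\varepsilon-o(1))n .
\]
Expanding $Q(v-nw_m^\sharp,v-nw_m^\sharp)$ and using \eqref{coercive}, we obtain
\[
\vn{v-nw_m^\sharp}_0\le(C\sqrt\varepsilon+o(1))n .
\]
The same bound follows for $\vn{w-nw_m}_\VV$. The functions $U_1,U_2,U_3$ span
$\PP$, and $|(U-nU_m,U_i)|\le(3\varepsilon+o(1))n$ for $i\le3$. Hence
\[
\vn{U-nU_m}_\XX\le(C\sqrt\varepsilon+o(1))n .
\]
Now $\lambda=\beta(U)$, and $R-1$ and $b$ are also bounded linear functionals of
$U$. The claims follow.
\end{proof}

\subsection*{The construction}
For $\eta>0$ and $\alpha\in\R^m$ with $|\alpha|\le\varepsilon$, write
\[
\eta\Big(U_m+\sum_{i\le m}\alpha_iU_i\Big)=P_{R,b}+\lambda h_2+w^\alpha,
\qquad w^\alpha\in\VV .
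\]
This determines $R$, $b$ and $\lambda$. Put $v=(w^\alpha)^\sharp$ and
$S_0^\alpha=M(\Sigma_v)$. These surfaces depend continuously on $\alpha$ in
$C^\infty$. By \eqref{symbol},
\begin{equation}\label{init0}
\sigma^{k-1}|\nabla^kv|\le C_k\eta\qquad(k\ge0).
\end{equation}
Fix $\varepsilon$ small and $L$ large so that Lemma \ref{Improve} applies and so
that, for small $\eta$, all $S_0^\alpha$ satisfy \eqref{control} strictly with
$n=\eta$. By \eqref{lin1}, \eqref{quad}, \eqref{flat} and Lemma \ref{Even},
\begin{equation}\label{init}
y=\alpha+o(1),\qquad\RR=o(\eta^2)\qquad\text{as }\eta\to0,
\end{equation}
uniformly in $\alpha$. Let $S_t^\alpha$ be the Willmore flow of $S_0^\alpha$. It is
$G$-symmetric by uniqueness. From now on
\[
n=n(t)=\eta e^{-\mu t}.
\]

\begin{lemma}\label{Apriori}
Suppose that $S_t^\alpha$ is $n(t)$-controlled on $[0,t_*]$. Then for
$0\le t_1\le t\le t_*$, with constants independent of $t_*$, $\alpha$ and small
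$\eta$,
\[
\frac{\RR(t)}{n(t)^2}\le\frac{\RR(0)}{\eta^2}+C\eta^{1/4},\qquad
|y(t)|\ge|y(t_1)|-C\eta^{1/4},\qquad[v]_\lambda\le Cn^{1/2}.
\]
\end{lemma}

\begin{proof}
Put $\omega=n^{1/4}(1+D/n^2)$. Since $0\le\W-\W(\Sigma)\le Cn^2$, the integral of
$D$ over $[k,k+1]\cap[0,t_*]$ is at most $Cn(k)^2$. Summing over $k$ gives
$\int_0^{t_*}\omega\,dt\le C\eta^{1/4}$. By \eqref{evol}, \eqref{aevol} and Lemma
\ref{Linear},
\[
\RR'=-2D+2\sum_{i\le m}\mu_i^2a_i^2+O(n^2\omega)\le-2\mu\RR+Cn^2\omega,\qquad
y_i'=(\mu-\mu_i)y_i+O(\omega).
\]
Thus $(\RR/n^2)'\le C\omega$. Since $\mu_i\le\mu$, also $|y|'\ge-C\omega$ almost
everywhere. This proves the first two claims.

For the third, fix a point of $\Sigma_v$ with image $Y$, and put
$d=n(t)+|Y+e_3|\approx\lambda/\sigma$. Rescale the domain of $M$ by $\sigma$ and
its target by $d$. Then $M$ and its inverse have uniformly bounded derivatives of
every order on balls of fixed size about these points. So bounds
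$|\nabla^kA|\le C\sigma^{-k-1}$ on $\Sigma_v$, for $k\le k_0$, are equivalent to
bounds $|\nabla^kA|\le Cd^{-k-1}$ on $S_t^\alpha$, for $k\le k_0$.

These bounds hold for $k=0$ by \eqref{control}, and for all $k$ at time zero by
\eqref{init0}. Since $n$ decreases, $|A|\le C/d$ in $B_{d/2}(Y)$ at all times up to
$t$. By Lemma \ref{Mono}, $\int|A|^2\le\varepsilon_0$ in $B_{cd}(Y)$ at those
times, if $c$ is small. Lemma \ref{KS}(iv) gives $|\nabla A|\le Cd^{-2}$ at $Y$,
and hence $\sigma^2|\nabla^3v|\le C$.

Now rescale a disc of radius $c\sigma$ in $\Sigma$ to unit size. On it, $\nabla v$
and $\sigma\nabla^2v$ are uniformly Lipschitz, and by Lemma \ref{Even} their $L^2$
norms are at most $C\vn v_0\le Cn$. They are therefore bounded by $Cn^{1/2}$.
Finally $|v|\le C\vn v_0\le Cn$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{TM2}]
Take $\eta$ small. Then
\[
\W(S_0^\alpha)\le\W(\Sigma)+C\eta^2<\min\{8\pi,\ \W(\xi_{g,1})+\kappa\},
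\]
so all the surfaces $S_t^\alpha$ are embedded. Define
\[
\Theta(\alpha,t)=\max_{0\le t'\le t}|y(\alpha,t')|+\varepsilon(1-e^{-t}).
\]
This function is strictly increasing in $t$. It is jointly continuous, by
continuous dependence of \eqref{WF} on the initial surface. By \eqref{init},
$\Theta(\alpha,0)<2\varepsilon$.

We claim that $S_t^\alpha$ is $n(t)$-controlled as long as
$\Theta\le3\varepsilon$. The parameters $(b,R,\lambda)$ are determined by the three
points $M(q_i)$, which move along the axis with the flow. Thus the parameters and
$v$ vary continuously in time, and the representation $S_t^\alpha=M(\Sigma_v)$
persists for a short time beyond any time at which \eqref{control} holds. On any
initial interval where \eqref{control} holds and $\Theta\le3\varepsilon$, Lemma
\ref{Apriori} and \eqref{init} give $\RR\le\varepsilon n^2$ and
$[v]_\lambda<n^{1/4}$. Lemma \ref{Improve} then makes the other inequalities in
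\eqref{control} strict. This proves the claim.

A controlled surface has $|A|\le C/n$. By Lemma \ref{KS}(v), either the flow exists
and is controlled for all time, or $\Theta$ reaches $3\varepsilon$ at a time
$t(\alpha)$ before the maximal time.

Suppose that the second case occurs for every $|\alpha|\le\varepsilon$. Strict
monotonicity of $\Theta$ makes $t(\alpha)$ continuous. By time $t(\alpha)$, the
norm $|y|$ has reached $2\varepsilon$, so Lemma \ref{Apriori} gives
$y(\alpha,t(\alpha))\ne0$. If $|\alpha|=\varepsilon$, the same lemma and
\eqref{init} give $y(\alpha,t)\ne0$ for all $t\le t(\alpha)$. Hence
$\alpha\mapsto y(\alpha,t(\alpha))$ maps the closed ball into
$\R^m\setminus\{0\}$. Its restriction to the boundary sphere is homotopic in
$\R^m\setminus\{0\}$ to $\alpha\mapsto y(\alpha,0)$, and so to the inclusion. This
contradicts Brouwer's theorem.

Therefore, for some $\alpha$, the flow exists and is $n(t)$-controlled for all
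$t\ge0$. By \eqref{scales} and Step 2 of the proof of Lemma \ref{Linear}, it
converges in the Hausdorff distance to the unit sphere. The surface
\[
\frac{S_t^\alpha-(b-R)e_3}{2R\lambda}
\]
is the image of $\Sigma_v+\lambda e_3$ under $X\mapsto X/|X|^2$. It converges
locally in $C^2$ to the inversion of $\Sigma$, which is not flat. Together with
$|A|\le C/n$, this gives $\max|A|\approx1/n=\eta^{-1}e^{\mu t}$. Since $m$ may be
taken arbitrarily large, so may $\mu$.
\end{proof}

\section{Appendix}

We use the notation of Section 3. Constants are independent of $s\in(0,1]$.

\begin{lemma}\label{Hardy}
Let $w,\varphi\in W^{2,2}(\Sigma)$.
\begin{enumerate}
\item[(i)] We have $\int\sigma^{-1}|w|_1^2\le C\vn w_+^2$.
\item[(ii)] The coefficients of $\ell_\varphi$ are bounded by $C\vn\varphi_-$. If
$\ell_\varphi=0$, then
\[
|\varphi|\le C\sigma^{3/2}\vn\varphi_-,\qquad
\int\sigma^{-3}|\varphi|_1^2\le C\vn\varphi_-^2 .
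\]
\end{enumerate}
\end{lemma}

\begin{proof}
On $\DD_1$ we have $\operatorname{div}(x/\sigma)\ge1/\sigma$. For $\psi$ supported
there, integration by parts and Cauchy--Schwarz give
$\int\sigma^{-1}\psi^2\le4\int\sigma|\nabla\psi|^2$. Applying this to fixed cutoffs
of $w$ and $\nabla w$ proves (i).

For (ii), assume $\vn\varphi_-=1$. Consider the radii $\tau_k=2^ks<2$, $k\ge0$. Let
$b_k=\vn{\nabla^2\varphi}_{L^2(\DD_{\tau_k})}$, and let $g_k$ be the mean of
$\nabla\varphi$ on $\DD_{\tau_k}$. Then $\sum_k\tau_k^{-1}b_k^2\le C$, and
Poincar\'e's inequality gives
\[
|g_k-g_0|\le C\sum_{j\le k}b_j\le C\tau_k^{1/2}.
\]
At the largest radius $|g_k|\le C$. So $|g_0|\le C$, and $\sup|\varphi|\le C$ by
Sobolev embedding. This bounds $\ell_\varphi$.

If $\ell_\varphi=0$, then $g_0=0$ and
$\vn{\nabla\varphi}_{L^2(\DD_{\tau_k})}\le C\tau_k\sum_{j\le k}b_j$. Young's
inequality for sequences yields
\[
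\sum_k\tau_k^{-3}\int_{\DD_{\tau_k}}|\nabla\varphi|^2
\le C\sum_k\Big(\sum_{j\le k}2^{(j-k)/2}\tau_j^{-1/2}b_j\Big)^2\le C .
\]
Also $\varphi$ has a zero in $\DD_s$, so the scaled Sobolev inequality gives
\[
\sup_{\DD_{\tau_k}}|\varphi|
\le C\big(\vn{\nabla\varphi}_{L^2(\DD_{\tau_k})}+\tau_kb_k\big)\le C\tau_k^{3/2}.
\]
Since $\sigma\ge1$ outside $\DD_1$, both estimates follow.
\end{proof}

\begin{lemma}\label{Dual}
For $w\in W^{2,2}\cap K^\perp$ there is $\varphi\in W^{2,2}\cap K^\perp$ with
$Q(w,\varphi)=\vn w_+^2$ and $\vn\varphi_-\le C\vn w_+$.
\end{lemma}

\begin{proof}
We follow Stein's argument for power weights \cite{Stein}. Let
$Jw=(w,\nabla w,\nabla^2w)$. Let $\mathcal G$ invert the operator of $Q$ on
$K^\perp$ and vanish on $K$. Then $\varphi=\mathcal GJ^*(\sigma Jw)$ satisfies
$Q(w,\varphi)=\int\sigma|Jw|^2$.

The operator $\Psi=J\mathcal GJ^*$ is pseudodifferential of order zero. It is
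bounded on $L^2$, and off the diagonal its kernel is bounded by
$C\operatorname{dist}^{-2}$. The sets $Z_k=\{2^ks\le\sigma<2^{k+1}s\}$ have area at
most $C(2^ks)^2$. If $k\ge j+2$, then $Z_j$ and $Z_k$ are at distance at least
$2^{k-1}s$. So the norm of $\Psi$ from $L^2(Z_j)$ to $L^2(Z_k)$ is at most
$C2^{-|j-k|}$, for all $j$ and $k$. For $\sigma^{-1/2}\Psi\sigma^{1/2}$ the
corresponding bound is $C2^{-|j-k|/2}$, which is summable. This operator is
therefore bounded on $L^2$. Applying it to $\sigma^{1/2}Jw$ gives the estimate.
\end{proof}

\begin{lemma}\label{Even}
Let $v$ be a $W^{2,2}$ function on a disc about $0$, with $v(-x)=v(x)$ and
$v(0)=0$. For circles and discs about $0$ in its domain,
\[
\int_{\partial\DD_\tau}|\nabla v|^2\le\tau^2\int_{\partial\DD_\tau}|\nabla^2v|^2
\quad\text{for a.e. }\tau,\qquad
\sup_{\DD_\tau}|v|\le C\vn{\nabla^2v}_{L^1(\DD_\tau)} .
\]
If $\chi$ is a cutoff at scale $\tau$ between $\DD_\tau$ and $\DD_{2\tau}$, then
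\begin{equation}\label{cut}
\vn{\nabla^2(\chi v)}_{L^2(\DD_{2\tau}\setminus\DD_\tau)}
\le C\vn{\nabla^2v}_{L^2(\DD_{2\tau}\setminus\DD_\tau)}
+C\tau^{-1}\vn{\nabla^2v}_{L^1(\DD_{2\tau})} .
\end{equation}
In particular, $|v|\le Cr\vn v_0$ and $\int r^{-2}|v|_1^2\le C\vn v_0^2$ for
$v\in\HH$. On $\VV$, multiplication by $\chi$ is uniformly bounded and converges
strongly to the identity as $\tau\to\infty$.
\end{lemma}

\begin{proof}
The gradient is odd, so it has mean zero on circles and discs about $0$. The first
inequality is then Wirtinger's. The second follows on the unit disc from
Poincar\'e's inequality, the embedding $W^{2,1}\subset C^0$ and $v(0)=0$, and in
general by scaling. The product rule gives \eqref{cut}. The remaining statements
follow from Cauchy--Schwarz, together with the fact that
$\tau^{-1}\vn\psi_{L^1(\DD_{2\tau})}\to0$ as $\tau\to\infty$ for every
$\psi\in L^2(\R^2)$.
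\end{proof}

\end{document}
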